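\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\RG}{\mathscr R}
\newcommand{\sD}{\mathsf D}
\newcommand{\sS}{\mathsf S}

\title{\bf Fixed-point annihilation and weakly first-order transitions in Dyson's hierarchical Potts model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the order of the phase transition of the $q$-state Potts model with interaction $\|x-y\|^{-d-\alpha}$ on the hierarchical lattice $\mathbb H^d_L$, for every $q\ge3$ and every $0<\alpha<d$, provided that $L^d$ is large in terms of $q$. There is a threshold $\alpha_c\in(0,d)$ such that the transition is continuous if $\alpha\ge\alpha_c$ and discontinuous if $\alpha<\alpha_c$, and the jump of the magnetisation satisfies
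\[
\theta(\beta_c)=\exp\left[-\frac{A+o(1)}{\sqrt{\alpha_c-\alpha}}\right]\qquad\text{as }\alpha\uparrow\alpha_c .
\]
For $\alpha\ge\alpha_c$ the critical total spin has a non-Gaussian scaling limit. The proof shows that two fixed points of the renormalisation map collide and disappear at $\alpha_c$. This confirms, for this model, the mechanism proposed by Nienhuis, Berker, Riedel and Schick (1979) and Cardy, Nauenberg and Scalapino (1980), now known as walking.
\end{abstract}

\section{Introduction}

In Dyson's \emph{hierarchical models} \cite{Dyson} the Euclidean distance is replaced by an ultrametric, and the renormalisation group becomes an exact recursion for a function of finitely many variables. They have often been the first setting in which a prediction of the renormalisation group could be proved. For example, their non-Gaussian fixed points were constructed in \cite{BS,CE,KW}; see \cite{BM} for a survey of the classical results.

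This paper is about a different prediction, which describes how a phase transition \emph{changes its order}. When $q\ge3$, the $q$-state Potts model is expected to have a continuous transition just above its lower-critical dimension and a discontinuous transition in high dimensions. The accepted explanation is that the critical fixed point meets a tricritical fixed point, after which both cease to exist. Just beyond the collision the renormalisation orbit moves very slowly, and the transition is discontinuous with an extremely small jump. We prove that this happens on hierarchical lattices of large branching number.

We first fix notation. For integers $d\ge1$ and $L\ge2$, the hierarchical lattice is $\mathbb H^d_L=\bigoplus_{i\ge1}(\mathbb Z/L\mathbb Z)^d$, with distance $\|x-y\|=L^{\max\{i:x_i\ne y_i\}}$ between distinct points. We write $\Lambda_n$ for the subgroup of points whose coordinates vanish beyond the $n$th, and call its cosets \textbf{$n$-blocks}. Let $v_1,\dots,v_q\in\R^{q-1}$ be unit vectors with $v_i\cdot v_j=-1/(q-1)$ for $i\ne j$. The \textbf{hierarchical Potts model} has spins $\sigma_x\in\{v_1,\dots,v_q\}$ and formal Gibbs weight
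\[
\exp\Big[-\frac\beta2\sum_{\{x,y\}}\|x-y\|^{-d-\alpha}\,|\sigma_x-\sigma_y|^2\Big].
\]
The \textbf{magnetisation} $\theta(\beta)$ is the maximum of $|\E\sigma_0|$ over all Gibbs measures, and $\beta_c=\inf\{\beta:\theta(\beta)>0\}$. (Equivalently, $\theta$ is the percolation probability of the associated wired random-cluster model.) Limits of Gibbs measures are Gibbs measures, so $\theta$ is upper semicontinuous. It is therefore continuous at $\beta_c$ exactly when $\theta(\beta_c)=0$.

There is a transition precisely when $\alpha<d$, and decreasing $\alpha$ acts like increasing the dimension. Easo, Hutchcroft and Kurrek \cite{EHK} studied the lower-critical case $\alpha=d$ and showed that the susceptibility is then double-exponential in $\beta$, for percolation and for every Potts model. We take up the question of what kind of transition appears once $\alpha<d$.

Most of what is known about the change of order comes from the square lattice, where it occurs as $q$ passes through $4$. Baxter \cite{Baxter} computed a latent heat of order $\exp(-c/\sqrt{q-4})$, and the location of the threshold was proved in \cite{DST,DGHMT}. Nienhuis, Berker, Riedel and Schick \cite{NBRS} attributed the threshold to a collision of fixed points in a Potts model with vacancies, and Cardy, Nauenberg and Scalapino \cite{CNS} derived the essential singularity from this picture. The mechanism is believed to operate in other dimensions \cite{NRM}, and also in gauge theories and quantum magnets \cite{KLSS,GRZ}. The planar proofs rest on duality and integrability, and do not construct the fixed points. For the Euclidean chain with interaction $|x-y|^{-1-\alpha}$, a threshold $\alpha_c(q)$ is seen numerically \cite{GU,RD}. Discontinuity is proved close to mean-field limits in \cite{BCC,GM}, and at $\alpha=1$ in \cite{ACCN}.

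Our main result gives both a sharp threshold and the essential singularity. We do not know of an earlier proof of this combination for a spin system that is not exactly solvable.

\begin{thm}\label{thm:main}
For each integer $q\ge3$ there exists $N_0$ such that the following holds whenever $L^d\ge N_0$. There are constants $\alpha_c\in(0,d)$ and $A\in(0,\infty)$, depending on $q$, $d$ and $L$, such that
\[
\theta(\beta_c)=0\quad\text{if }\alpha_c\le\alpha<d,\qquad\qquad\theta(\beta_c)>0\quad\text{if }0<\alpha<\alpha_c,
\]
and
\begin{equation}\label{eq:miransky}
\theta(\beta_c)=\exp\left[-\frac{A+o(1)}{\sqrt{\alpha_c-\alpha}}\right]\qquad\text{as }\alpha\uparrow\alpha_c .
\end{equation}
Moreover, $L^{(d-\alpha_c)/2}=\frac{q-1}{q-2}-\Theta\big(L^{-d}\log L^d\big)$ as $L^d\to\infty$ with $q$ fixed.
\end{thm}

\begin{remark}
The constant $N_0$ does not depend on $\alpha$, so the theorem describes the whole interval $0<\alpha<d$ on a fixed lattice. The assumption that $L^d$ is large is essential to our proof. We do not settle Dyson's original case $L^d=2$, non-integer $q$, or the Euclidean problem.
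\end{remark}

\noindent\textbf{Critical behaviour.} We also describe the critical point throughout the continuous regime, including at the threshold. Under \emph{periodic boundary conditions}, a configuration on $\Lambda_n$ is weighted using the energy per period of its periodic extension.

\begin{thm}\label{thm:limit}
In the setting of Theorem \ref{thm:main}, let $\alpha_c\le\alpha<d$ and $\beta=\beta_c$. Then there is a unique Gibbs measure, and $\|x\|^{d-\alpha}\,\E[\sigma_0\cdot\sigma_x]$ converges to a positive finite limit as $\|x\|\to\infty$. Under periodic boundary conditions, $L^{-(d+\alpha)n/2}\sum_{x\in\Lambda_n}\sigma_x$ converges in distribution to a non-Gaussian limit.
\end{thm}

\noindent\textbf{About the proof.} When $L^d$ is large, one renormalisation step is a mean-field problem. A block is then either ordered or disordered, and a disordered block acts as a vacancy at the next scale, as envisaged in \cite{NBRS}. The argument is organised as follows.
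\begin{itemize}
\item Section \ref{sec:frame} introduces the renormalisation map and explains how to read off the Gibbs measures from its orbit.
\item Section \ref{sec:mf} analyses the mean-field Potts model with vacancies. Its key conclusion is that vacancies strictly increase the jump of the magnetisation.
\item Section \ref{sec:small} proves discontinuity when $L^{-\alpha}$ is not small, by propagating log-concavity through the scales.
\item Section \ref{sec:large} contains the main argument. The collision takes place when a block contains a bounded number of vacancies, so it cannot be seen at the leading mean-field order. In this window the renormalisation map converges to an explicit planar map with a saddle-node. We show that the critical orbit of the exact map enters the resulting bottleneck, and compute the time it takes to leave.
\item Section \ref{sec:limit} proves Theorem \ref{thm:limit}. The renormalisation map is a gradient ascent, in analogy with the local potential approximation \cite{Zumbach,GHM}, and we deduce convergence by the method of {\L}ojasiewicz and Simon \cite{Loj,Simon}.
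\end{itemize}

\section{The renormalisation framework}\label{sec:frame}

Throughout the paper $0<\alpha<d$, and we write
\[
N=L^d,\qquad \ell=L^{(d-\alpha)/2}>1,\qquad \zeta=L^{-\alpha}=\ell^2/N<1,\qquad G(h)=e^{-|h|^2/2}.
\]
The letter $Z$ denotes a standard Gaussian vector in $\R^{q-1}$. A function on $\R^{q-1}$ is \textbf{symmetric} if it is invariant under the linear maps that permute $v_1,\dots,v_q$. This section does not require $N$ to be large.

\medskip\noindent\textbf{Block spins.} Define $s>0$ by $\beta=s^2(\zeta^{-1}-1)/(1-\zeta/N)$. For an $n$-block $B$, let $Y_B=s\ell^nN^{-n}\sum_{x\in B}\sigma_x$ and let $B^+$ be the $(n+1)$-block containing $B$. We abbreviate $Y_n=Y_{\Lambda_n}$. If $\sigma:\mathbb H^d_L\to\R^{q-1}$ is constant outside a finite set then
\begin{equation}\label{eq:energy}
\beta\sum_{\{x,y\}}\|x-y\|^{-d-\alpha}|\sigma_x-\sigma_y|^2=\sum_B|Y_B-\ell^{-1}Y_{B^+}|^2,
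\end{equation}
where the second sum is over all blocks. Indeed, neither side changes when a constant is added to $\sigma$, and if $\|x-y\|=L^k$ then the coefficient of $\sigma_x\cdot\sigma_y$ on the right is $-2s^2(\zeta^{-1}-1)\sum_{n\ge k}(\ell/N)^{2n}=-2\beta L^{-(d+\alpha)k}$. The periodic measure $\P_n^{\rm per}$ on $\Lambda_n$ has weight $\exp[-\frac12\sum_{B\subsetneq\Lambda_n}|Y_B-\ell^{-1}Y_{B^+}|^2]$. We write $\P_{n,h}$ for $\P_n^{\rm per}$ tilted by $G(h-Y_n)$.

\medskip\noindent\textbf{The renormalisation map.} Define a Markov operator $P$ and a map $\RG$ by
\[
Pf(h)=\E f\Big(\frac{h+\sqrt{1-\zeta}\,Z}{\ell}\Big),\qquad \RG w=P[w^N].
\]
This is a form of the classical hierarchical recursion \cite{Baker,CE}.

\begin{lem}\label{lem:rec}
There are constants $c_n\ge1$ such that the functions $w_n(h)=c_n\E_n^{\rm per}G(h-Y_n)$ satisfy
\[
w_{n+1}=\RG w_n\qquad\text{and}\qquad1\le\|w_n\|_\infty^N\le\zeta^{-(q-1)}
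\]
for all $n\ge0$. Moreover, $\P_{n+1,h}=\int\P_{n,k}^{\otimes N}\,Q_n(h,dk)$, where $Q_n(h,dk)=P(h,dk)\,w_n(k)^N/w_{n+1}(h)$.
\end{lem}

\begin{proof}
For vectors $y_1,\dots,y_N$ with mean $\bar y$, Gaussian integration gives
\[
P\Big[\prod_iG(\cdot-y_i)\Big](h)=\zeta^{(q-1)/2}e^{-\frac12\sum_i|y_i-\bar y|^2}G(h-\ell\bar y).
\]
This proves the recursion, with $c_0$ arbitrary, and the formula for $\P_{n+1,h}$. Since $\log w_n+|h|^2/2$ is convex, we have $w_n\ge\|w_n\|_\infty G(\cdot-k)$ when $k$ maximises $w_n$. Hence $\zeta^{(q-1)/2}\|w_n\|_\infty^N\le\|w_{n+1}\|_\infty\le\|w_n\|_\infty^N$. It follows that $N^{-n}\log\|w_n\|_\infty$ converges, and we choose $c_0$ to make the limit zero. Summing the increments gives $0\le\log\|w_n\|_\infty\le\frac{q-1}{2(N-1)}\log\zeta^{-1}$. Finally, $c_n\ge\|w_n\|_\infty\ge1$.
\end{proof}

For the rest of this section, $C$ depends only on $q$ and on a lower bound for $\zeta$. We have
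\begin{equation}\label{eq:wide}
c_n\E_n^{\rm per}e^{-|h-Y_n|^2/4}=2^{(q-1)/2}\,\E w_n(h+Z)\le C,
\end{equation}
so the derivatives of $w_n$ of order at most three are bounded by $C$. Using convexity once more,
\begin{equation}\label{eq:harnack}
w_n(k)\ge w_n(h)\exp\big[-C|k-h|/w_n(h)-|k-h|^2/2\big]\qquad\text{for all }h,k.
\end{equation}

\medskip\noindent\textbf{Gibbs measures.} We call $M\in\R^{q-1}$ a \textbf{phase} if $M=\E\sigma_0$ for some extremal Gibbs measure. The next lemma says that phases follow the near-maximisers of the functions $w_n$.

\begin{lem}\label{lem:phase}
An extremal Gibbs measure with $\E\sigma_0=M$ can be coupled with random vectors $(h_n)_{n\ge0}$ as follows. Given $h_n$, the spins in $\Lambda_n$ have law $\P_{n,h_n}$; given $h_{n+1}$, the vector $h_n$ has law $Q_n(h_{n+1},\cdot)$; and
\begin{equation}\label{eq:phase}
\E\,w_n(h_n)^{-N}\le1,\qquad\|h_n-s\ell^nM\|_{L^4}\le\frac C{\ell-1},\qquad\|Y_n-h_n\|_{L^4}\le C .
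\end{equation}
Conversely, if $M\in\R^{q-1}$ satisfies $\inf_nw_n(s\ell^nM)>0$ then $\theta(\beta)\ge|M|$.
\end{lem}

\begin{proof}
The spins outside $\Lambda_k$ act on $\Lambda_k$ in the same way as a constant boundary condition $M'$ with $|M'|\le1$. By \eqref{eq:energy}, the conditional law in $\Lambda_k$ is $\P_k^{\rm per}$ tilted by $\exp[-|Y_k-s\ell^kM'|^2/(2+2a^2)]$, where $1+a^2=(N-\zeta)/(N-1)$. This is the mixture of the measures $\P_{k,h_k}$ in which $h_k$ has the law of $s\ell^kM'+aZ$ tilted by $w_k$. Lemma \ref{lem:rec} then supplies $h_{k-1},\dots,h_0$.

Since $c_k\ge1$ and $|Y_k|\le s\ell^k$, we have $\E w_k(h_k)^{-1}\le\exp[O(\ell^{2k})]$ as $k\to\infty$. The definition of $Q_n$ gives $\E w_n(h_n)^{-N}=\E w_{n+1}(h_{n+1})^{-1}$. By Jensen's inequality this quantity is at most $\exp[O(\ell^{2k}N^{n+1-k})]$, which tends to $1$ as $k\to\infty$. The definition of $Q_n$ and \eqref{eq:wide} also give
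\[
\E\big[w_{n+1}(h_{n+1})e^{|h_{n+1}-\ell h_n|^2/4}\big]\le C,\qquad\E\big[w_n(h_n)e^{|Y_n-h_n|^2/4}\big]\le C .
\]
By Cauchy--Schwarz, $\E e^{|h_{n+1}-\ell h_n|^2/8}$ and $\E e^{|Y_n-h_n|^2/8}$ are at most $C$ once $k$ is large. In particular each $h_n$ is tight as $k\to\infty$. Take a subsequential limit of the joint laws. The conditional laws persist because they are continuous in $h$, and the bounds persist by Fatou's lemma. In the limit, $\ell^{-n}h_n$ and $\ell^{-n}Y_n$ converge to the same random variable. It is tail measurable and has mean $sM$, so it equals $sM$. Summing the increments of $\ell^{-n}h_n$ completes the proof of \eqref{eq:phase}.

For the converse, use the constant boundary condition $M$ outside $\Lambda_k$. By \eqref{eq:harnack}, both $\E w_k(h_k)^{-1}$ and $\E|h_k-s\ell^kM|$ are bounded in $k$. Hence so is $\E|Y_k-s\ell^kM|$, and $\E\sigma_0=\E Y_k/(s\ell^k)\to M$. Any subsequential limit is a Gibbs measure with $\E\sigma_0=M$.
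\end{proof}

\section{The mean-field approximation}\label{sec:mf}

We will approximate $w_n$ by multiples of the functions
\[
W_{s,p}=\frac1{1+p}\Big(pG+\sum_{j=1}^qG(\cdot-sv_j)\Big),\qquad s\ge0,\quad p\in[0,\infty].
\]
Here $p$ is the weight of a vacancy, and $w_0$ is a multiple of $W_{s,0}$. Let $\cO$ be the set of $(s,p)$ for which $W_{s,p}$ has a non-zero global maximiser, and put
\[
\rho=\frac1{q-1},\qquad m_*=1-\rho,\qquad s_*^2=\frac{2\log(q-1)}{1-\rho^2},\qquad r_*=m_*s_*,\qquad b=\rho s_*^2 .
\]
For $p=0$ the next lemma is the usual description of the Curie--Weiss--Potts model \cite{EW}.

\begin{lem}\label{lem:mf}
\begin{enumerate}
\item[(i)] Every global maximiser of $W_{s,p}$ is non-degenerate. If $(s,p)\in\cO$, the non-zero global maximisers are $rv_1,\dots,rv_q$ for a single $r=r(s,p)>0$.
\item[(ii)] The global maximisers of $W_{s_*,0}$ are $0$ and the points $r_*v_j$. Every point of $\cO$ other than $(s_*,0)$ has $s>s_*$ and $r>m_*s$.
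\item[(iii)] The matrix $H_j=-\nabla^2\log W_{s_*,0}(r_*v_j)$ has eigenvalue $1-b>0$ on $v_j$ and eigenvalue $1-\rho b$ on $v_j^\perp$. Moreover, $2b(e^{r_*^2/2}-1)>r_*^2$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $s>0$ and $p<\infty$. Then $W=W_{s,p}$ is a multiple of $G(h)(\tilde p+\sum_je^{x_j})$, where $x_j=sv_j\cdot h$ and $\tilde p=pe^{s^2/2}$. Write $\omega_j=e^{x_j}/(\tilde p+\sum_ie^{x_i})$.

(i) Fix $|h|$, and move three of the $x_j$ around the circle on which their sum and their sum of squares are constant. The derivative of $\sum e^{x_j}$ is the derivative of $\frac13\sum x_j^3$ times a second divided difference of the exponential function, which is positive. At a maximum, the two smallest of the three coordinates are therefore equal. This holds for every triple, so each maximiser lies on a ray $\R_+v_j$.

On such a ray put $h=rv_1$, $t=sr$ and $\phi(t)=(e^t+(q-1)e^{-\rho t})/q$. The derivative of $W$ along the ray is a positive function times
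\[
(s^2-t)e^{(1+\rho)t}-\tilde p\,te^{\rho t}-s^2-t/\rho .
\]
This vanishes at $0$, and for $k\ge1$ its $k$th Taylor coefficient has the sign of $s^2(1+\rho)-k-\tilde pkq^{1-k}-\rho^{-1}\mathbf 1_{k=1}$. This sequence is concave because $q\ge3$, so it changes sign at most twice. By Descartes' rule there are at most two positive critical points, counted with multiplicity. Hence there is at most one local maximum with $r>0$, and it is non-degenerate along the ray.

At this point $r=s(\omega_1-\omega_2)$ and $\log(\omega_1/\omega_2)=(1+\rho)sr$. The eigenvalue of $-\nabla^2\log W$ on $v_1^\perp$ is thus
\begin{equation}\label{eq:perp}
1-s^2(1+\rho)\omega_2=1-\frac{\omega_2\log(\omega_1/\omega_2)}{\omega_1-\omega_2}>0 .
\end{equation}
At the origin the Hessian is scalar and the third derivative along $v_1$ is positive, so a maximum there is also non-degenerate.

(ii) Let $t_*=s_*r_*$. Up to an additive constant,
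\begin{equation}\label{eq:cosh}
\log\phi(t)=\tfrac12m_*t+\log\cosh\big(\tfrac12(1+\rho)(t-t_*/2)\big).
\end{equation}
Hence $r\mapsto W_{s_*,0}(rv_1)$ is symmetric about $r_*/2$. Its two positive critical points are then $r_*/2$ and $r_*$, which proves the first claim. For $h\ne0$, the ratio $W_{s,p}(h)/W_{s,p}(0)$ is strictly decreasing in $p$, and for $p=0$ it is strictly increasing in $s$. So the other points of $\cO$ have $s>s_*$.

Now let $(s,p)\in\cO$, and put $m=r/s$ and $t=sr$. Let $f=(\tilde p+q\phi)/(\tilde p+q)\le\phi$. Criticality of $rv_1$ reads $f'(t)/f(t)=m$, and $W(rv_1)\ge W(0)$ reads $f(t)\ge e^{mt/2}$. The function $\psi(x)=x/(1-e^{-x/2})$ is strictly increasing, so
\begin{equation}\label{eq:psi}
\frac{t\phi'(t)}{\phi(t)-1}=\frac{mt}{1-1/f(t)}\le\psi(mt)\le\psi(2\log\phi(t)).
\end{equation}
Comparing the two ends gives $2\log\phi(t)-t(\log\phi)'(t)\ge0$. The function on the left has a double zero at $0$, and by \eqref{eq:cosh} it vanishes at $t_*$, is strictly concave on $(0,t_*/2)$ and is strictly convex afterwards. Hence $t\ge t_*$. If $t=t_*$ then equality holds throughout \eqref{eq:psi}, which forces $(s,p)=(s_*,0)$.

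For $t>t_*$, consider
\[
\Phi(t)=\phi'(t)(1-e^{-m_*t/2})-m_*(\phi(t)-1).
\]
This is a linear combination of five exponentials, so it has at most four real zeros counted with multiplicity. It has a triple zero at $0$. It also vanishes at $t_*$, since $\phi(t_*)=e^{m_*t_*/2}$ and $\phi'(t_*)=m_*\phi(t_*)$. As $\Phi$ is positive at $+\infty$, we conclude that $\Phi'(t_*)>0$ and that $\Phi>0$ on $(t_*,\infty)$. Thus $\psi(m_*t)<t\phi'(t)/(\phi(t)-1)\le\psi(mt)$, and $m>m_*$.

(iii) By \eqref{eq:cosh} we have $(\log\phi)''(t_*)=(\log\phi)''(0)=\rho$, which gives the first eigenvalue. The second follows from \eqref{eq:perp}, where now $\omega_2=\rho/q$. Finally, $0<\Phi'(t_*)=\rho(e^{r_*^2/2}-1)-m_*^2/2$.
\end{proof}

To obtain uniform estimates we add $s=\infty$ to the parameter space. As $s\to\infty$ the $q+1$ bumps of $W_{s,p}$ decouple, so that $r-s\to0$ and the condition for belonging to $\cO$ becomes $p\le1$. In this way $\cO$ becomes a compact subset of $[0,\infty]^2$. By non-degeneracy, $r(s,p)v_1$ continues as a local maximiser on a small compact neighbourhood $\cO'$ of $\cO$, on which we may assume $p\le2$. On $\cO'$ we define the continuous function
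\[
\Delta(s,p)=\log\frac{W_{s,p}(r(s,p)v_1)}{W_{s,p}(0)}\in(-\infty,\infty],
\]
so that $\cO=\{\Delta\ge0\}$. Let $\|f\|=\|f\|_{L^1}+\sum_{j\le3}\|\nabla^jf\|_\infty$. From now on, constants depend only on $q$ unless we say otherwise.

\begin{lem}[One step]\label{lem:step}
There are positive constants $\delta,\delta_0,\zeta_0,C$ with $C\zeta_0\le\delta/2$ such that the following holds for $\zeta\le\zeta_0$. Let $w$ be positive and symmetric, with $\eps:=\|w-W_{s,p}\|\le\delta$. Then a multiple of $\RG w$ is within distance $C\zeta$ of some $W_{s',p'}$. If $(s,p)\notin\cO'$ then $p'=\infty$. If $(s,p)\in\cO'$ then
\[
s'=\ell\big(r(s,p)+O(\eps+N^{-1})\big),\qquad
\log p'=\begin{cases}-N\Delta(s,p)+O(N\eps+1)&\text{if }\Delta(s,p)\le\delta_0,\\-\infty&\text{if }\Delta(s,p)>\delta_0.\end{cases}
\]
\end{lem}

\begin{proof}
Let $G_t=t^{-(q-1)/2}G(\cdot/\sqrt t)$, so that $\RG w$ is a multiple of $\int G_{1-\zeta}(\cdot-\ell k)w(k)^Ndk$. Suppose that $(s,p)\in\cO'$ and $\Delta\le\delta_0$. Let $B_0,B_1,\dots,B_q$ be balls of a fixed small radius centred at $0,rv_1,\dots,rv_q$. (When $(s,p)$ is close to $(s_*,0)$, we centre $B_j$ at $r_*v_j$ instead.) Take $\cO'$, $\delta_0$ and then $\delta$ small. By Lemma \ref{lem:mf} and compactness, $-\nabla^2\log w\ge c$ on these balls and $w\le(1-c)\|w\|_\infty$ outside them. As $\|w\|_{L^1}$ is bounded, the outside carries a fraction $O(e^{-cN})$ of the measure $w^Ndk$. Define
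\begin{equation}\label{eq:update}
Z_j=\int_{B_j}w^Ndk,\qquad p'=\frac{Z_0}{Z_1},\qquad s'v_1=\frac\ell{Z_1}\int_{B_1}k\,w(k)^Ndk,
\end{equation}
noting that the last integral is parallel to $v_1$ by symmetry.

By Laplace's method, $Z_j$ is within a constant factor of $N^{-(q-1)/2}\max_{B_j}w^N$. Also, the measure $w^Ndk/Z_j$ on $B_j$ has variance $O(1/N)$, and its mean is within $O(1/N)$ of the maximiser of $w$ in $B_j$. This gives the formulas for $s'$ and $p'$. Expanding $G_{1-\zeta}(\cdot-\ell k)$ to second order about the mean on each ball gives the error bound $O(\zeta+\ell^2/N)=O(\zeta)$. The other two cases are the same, using only $B_0$ or only $B_1,\dots,B_q$.
\end{proof}

\section{The case of small $\alpha$}\label{sec:small}

We first deal with the range in which Lemma \ref{lem:step} does not apply.

\begin{prop}\label{prop:small}
Fix $\zeta_0>0$. If $N$ is sufficiently large and $\zeta>\zeta_0$, then $0<\beta_c<\infty$ and $\theta(\beta_c)\ge m_*/2$.
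\end{prop}

\begin{proof}
Constants in this proof may depend on $\zeta_0$, so that $\ell$ is of order $\sqrt N$. Let $M$ be a phase. By Lemmas \ref{lem:rec} and \ref{lem:phase}, for each $n$ there is a point $k_n$ with
\begin{equation}\label{eq:kn}
|k_n-s\ell^nM|\le CN^{-1/2},\qquad w_n(k_n)\ge e^{-C/N}\|w_n\|_\infty .
\end{equation}
Fix a small $\eps>0$. For large $N$, the case $n=0$ and Lemma \ref{lem:mf} leave two possibilities. Either $s\ge s_*-\eps$ and $|M|\ge m_*/2$, or else $s\le s_*+\eps$ and $|k_0|\le\eps$. By upper semicontinuity of $\theta$, it suffices to show that $M=0$ in the second case.

In that case there are constants $A_0\in(0,1]$ and $R_0\ge\eps$ such that $-\nabla^2\log w_0\ge A_0$ on the ball $B(R_0)$ about the origin. Put $R_n=(\ell/10)^nR_0$ and $A_{n+1}=A_n-e^{-R_{n+1}^2}$, so that $A_n\ge A_0/2$ for large $N$. We prove by induction that $|k_n|\le R_n$ and that $-\nabla^2\log w_n\ge A_n$ on $B(R_n)$.

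Assume this for $n$. By symmetry $\nabla w_n(0)=0$, so $w_n(k_n)\le w_n(0)e^{-A_n|k_n|^2/2}$. Then \eqref{eq:kn} gives $w_n(0)\ge e^{-C/N}$ and
\begin{equation}\label{eq:Msmall}
|s\ell^nM|\le CN^{-1/2}.
\end{equation}
Hence $|k_{n+1}|\le C\le R_{n+1}$, and $w_{n+1}\ge w_n(0)^NP[G^N]\ge cG$. Now write
\[
w_{n+1}=P[w_n^N\mathbf 1_{B(R_n)}]+P[w_n^N\mathbf 1_{B(R_n)^c}].
\]
Say that $f$ is $A$-log-concave if $fe^{A|h|^2/2}$ is log-concave. By Pr\'ekopa's theorem, the convolution of an $A$-log-concave and an $A'$-log-concave function is $(1/A+1/A')^{-1}$-log-concave \cite{BL}. The first term is therefore log-concave with constant $(\zeta/A_n+1-\zeta)^{-1}\ge A_n$. On $B(R_{n+1})$, the second term and its first two derivatives are $O(e^{-25R_{n+1}^2})$ by a Gaussian tail bound. Since $w_{n+1}\ge cG$ and $w_{n+1}$ has bounded derivatives, this term changes the Hessian of the logarithm by at most $e^{-R_{n+1}^2}$. This completes the induction, and \eqref{eq:Msmall} for all $n$ implies $M=0$.
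\end{proof}

\section{The case of large $\alpha$}\label{sec:large}

In this section $\zeta\le\zeta_0$, where $\zeta_0$ is a sufficiently small constant, and $N$ is large. Our goal is the following.

\begin{prop}\label{prop:large}
The conclusions of Theorem \ref{thm:main} hold in the range $L^{-\alpha}\le\zeta_0$.
\end{prop}

\subsection{The critical orbit}

Starting from $(s_0,p_0)=(s,0)$, Lemma \ref{lem:step} produces a sequence $(s_n,p_n)$ such that a multiple of $w_n$ is within $C\zeta$ of $W_{s_n,p_n}$. Write $\Delta_n=\Delta(s_n,p_n)$. Choose $S\ge2\ell/(\ell-1)$ so large that, for $s\ge S$, we have $\Delta(s,0)>\delta_0$ and Lemma \ref{lem:step} gives $|s'/\ell-s|\le1$ on $\cO'$. If the sequence stays in $\cO'$ and $s_n\ge S$, then $s_j\ge S$ for all $j\ge n$, and
\begin{equation}\label{eq:growth}
s_\infty:=\lim_{j\to\infty}\ell^{-j}s_j\quad\text{exists and satisfies}\quad|s_n-\ell^ns_\infty|\le\frac\ell{\ell-1}\le\frac{s_n}2 .
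\end{equation}

\begin{lem}\label{lem:crit}
We have $0<\beta_c<\infty$, and the following hold at $\beta=\beta_c$.
\begin{enumerate}
\item[(i)] For every $n$, we have $(s_n,p_n)\in\cO'$ and $\Delta_n\ge-C\zeta$.
\item[(ii)] There is no $n$ with $s_n\ge S$ and $\Delta_n>\delta_0$.
\item[(iii)] If $(s_n)$ is bounded then $\theta(\beta_c)=0$. Otherwise $\theta(\beta_c)=s_\infty/s_0>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $M$ be a phase. By \eqref{eq:phase} and Lemma \ref{lem:rec}, we have $w_n(h_n)\ge\frac12\|w_n\|_\infty$ with probability at least $1/2$. It follows that the distance from $s_0\ell^nM$ to $\{0,s_nv_1,\dots,s_nv_q\}$ is bounded in $n$. Here $0$ may be omitted when $p_n=0$, and the other points may be omitted when $p_n=\infty$.

If $(s_n,p_n)\notin\cO'$ for some $n$, then $p_j=\infty$ for all $j>n$, and so $\theta(\beta)=0$. If $s_n\ge S$ and $\Delta_n>\delta_0$ for some $n$, then $p_j=0$ for all $j>n$, and $\theta(\beta)>0$ by \eqref{eq:growth}. Taking $n=0$ shows that $0<\beta_c<\infty$. Each conclusion also holds for all nearby values of $\beta$. Indeed, up to a constant multiple $w_n$ depends continuously on $\beta$, so the iteration can be restarted at time $n$ from the same pair $(s_n,p_n)$. Hence neither situation occurs at $\beta_c$. The bound on $\Delta_n$ follows from $p_{n+1}\le2$.

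If $(s_n)$ is bounded, the first paragraph shows that $0$ is the only phase. Otherwise it shows that $\theta(\beta_c)\le s_\infty/s_0$. For the reverse inequality, note that $w_n(s_nv_1)\ge c$ because $p_n\le2$, and apply \eqref{eq:growth}, \eqref{eq:harnack} and the converse part of Lemma \ref{lem:phase}.
\end{proof}

From now on $\beta=\beta_c$. Let $\ell_*=1/m_*$. By Lemma \ref{lem:crit}(i), the points $(s_n,p_n)$ are as close to $\cO$ as we like when $\zeta_0$ is small. If $\ell\ge\ell_*+1$, Lemma \ref{lem:mf}(ii) therefore gives $s_{n+1}\ge(1+m_*/2)s_n$ for all $n$, and the transition is discontinuous. We assume henceforth that $\ell\le\ell_*+1$, so that $\zeta=O(1/N)$.

\subsection{Away from the threshold}

We now magnify a neighbourhood of $(s_*,0)$. Write $W_*=W_{s_*,0}$, and for a symmetric function $u$ let
\[
\sD u=u(r_*v_1)-u(0),\qquad\sS u=\frac{r_*}{1-b}\,v_1\cdot\nabla u(r_*v_1).
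\]
To first order, multiplying $W_*$ by $1+u$ changes $\Delta$ by $\sD u$ and changes $r$ by $\sS u/r_*$. Put $a_1=m_*r_*$ and $a_2=e^{s_*^2/2}(1-e^{-r_*^2/2})/q$. Let $u_1=a_1^{-1}\partial_s\log W_{s,0}|_{s=s_*}$ and $u_2=G/(a_2W_*)$. At the point $rv_1$ we have $a_1u_1=r(\log\phi)'(s_*r)-s_*$ and $a_2u_2=e^{s_*^2/2}/(q\phi(s_*r))$. Therefore
\begin{equation}\label{eq:coeff}
\sD u_1=1,\quad\sD u_2=-1,\quad\mu:=\sS u_1=\frac{1+b}{1-b},\quad\kappa:=-\sS u_2=\frac{r_*^2}{(1-b)(e^{r_*^2/2}-1)} .
\end{equation}
The inequality in Lemma \ref{lem:mf}(iii) says exactly that
\[
\gamma:=\mu-\kappa>1 .
\]
We use the coordinates
\[
X=a_1N(s-\bar s),\qquad y=a_2Np,\qquad\lambda=a_1r_*N(\ell-\bar\ell),
\]
where
\begin{equation}\label{eq:base}
\bar s=s_*+\frac{\log N+\bar c_1}{a_1N},\qquad\bar\ell=\ell_*-\frac{(\mu-1)\log N+\bar c_2}{a_1r_*N}.
\end{equation}
The constants $\bar c_1,\bar c_2$ will be chosen in Lemma \ref{lem:limitmap}. By \eqref{eq:coeff}, as $N\to\infty$,
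\begin{equation}\label{eq:base2}
N\Delta(\bar s,0)=\log N+\bar c_1+o(1),\qquad a_1N\big(\bar\ell\,r(\bar s,0)-\bar s\big)=(\mu-1)\bar c_1-\bar c_2+o(1).
\end{equation}

Fix a small $\eta>0$, and let $[t]$ stand for $t$ multiplied by some factor in $[1-\eta,1+\eta]$. Call $n$ \textbf{near} if $s_n\le s_*+\eps$, where $\eps$ is small in terms of $\eta$. For near $n$, the point $(s_n,p_n)$ is close to $(s_*,0)$ by Lemmas \ref{lem:mf}(ii) and \ref{lem:crit}(i). Lemma \ref{lem:step}, \eqref{eq:base2} and the mean value theorem then give
\begin{align}
X_{n+1}&=[\lambda]+\mu[X_n]-\kappa[y_n]+O(1),\label{eq:X}\\
\log y_{n+1}&=[y_n]-[X_n]+O(1).\label{eq:y}
\end{align}
By Lemma \ref{lem:mf}(ii) and compactness, there is also $c>0$ such that
\begin{equation}\label{eq:far}
s_{n+1}\ge(1+c)s_n\qquad\text{if $n$ is not near and }\ell\ge\ell_*-c .
\end{equation}

\begin{lem}\label{lem:apriori}
For every sufficiently large constant $\Lambda$ there is a constant $K$ such that the following hold for large $N$. If $\lambda\le-\Lambda$ then $(s_n)$ is bounded, and if $\lambda\ge\Lambda$ then it is unbounded. If $|\lambda|\le\Lambda$ then:
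\begin{enumerate}
\item[(i)] $X_n\ge-K$ and $y_n\le K(1+X_n^+)$ for all $n$;
\item[(ii)] $X_{n+1}\ge X_n+1$ whenever $X_n\ge K$;
\item[(iii)] $X_n\le K(1+y_n)$ whenever $n$ is near or $n=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $R_n=1+|\lambda|+X_n^+$. By \eqref{eq:X} we have $R_{n+1}\le CR_n$ for near $n$. We claim that $y_n\le C_1R_n$ for all $n$ if $C_1$ is large. If this fails at $n$, then $n$ is near because $y_n\le2a_2N$, and \eqref{eq:y} gives $y_{n+1}\ge e^{y_n/2}$. The claim then fails at $n+1$ too, and by iteration $y_j\to\infty$. This contradicts $y_j\le2a_2N$.

For near $n$, we insert the claim at time $n+1$ into \eqref{eq:y} and obtain $[y_n]-[X_n]\le C+\log R_n$. Using \eqref{eq:X}, and taking $\eta$ small, we deduce that
\begin{equation}\label{eq:lower}
X_n\ge-C-C\log R_n,\qquad X_{n+1}\ge[\lambda]+\tfrac12(1+\gamma)X_n^+-C-C\log R_n .
\end{equation}
Together with \eqref{eq:far}, this proves (i), (ii) and the statement for $\lambda\ge\Lambda$.

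We make two further observations. First, there is a constant $C_2$ such that $y_n\le1$ and $X_n\ge C_2$ imply $y_{n+1}\le1$. This follows from \eqref{eq:y} if $n$ is near, and from $\Delta_n\ge c$ if it is not. Second, if $y_n\le1$ for all large $n$ then $(s_n)$ is bounded, by Lemma \ref{lem:crit}(ii).

Let $\lambda\le-\Lambda$. If $X_n<C_2$ for some $n$, then \eqref{eq:X} gives $X_{n+1}\le\lambda/2$, which contradicts the first bound in \eqref{eq:lower} at time $n+1$. Thus $X_n\ge C_2$ for all $n$. Since $y_0=0$, the two observations show that $(s_n)$ is bounded.

Finally, suppose that (iii) fails at $n$, with $K$ large. Then $y_{n+1}\le1$. By (ii) and the first observation, $X_j\to\infty$ while $y_j\le1$ for all $j>n$. This contradicts the second observation.
\end{proof}

\subsection{Annihilation}

It remains to treat $|\lambda|\le\Lambda$. The $O(1)$ terms in \eqref{eq:X} and \eqref{eq:y} now matter, so we keep track of the whole function $w_n$. Let $\mathcal B$ be the Banach space of complex symmetric $C^3$ functions for which $\|g\|_{\mathcal B}=\max_{j\le3}\sup_he^{|h|^2/4}|\nabla^jg(h)|$ is finite. To $z=(X,y,g)\in\mathbb C^2\times\mathcal B$ we associate
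\[
w=pG+\sum_jG(\cdot-sv_j)+g/N .
\]
Define $T_N(z,\lambda)=(X',y',g')$ by taking $s'$ and $p'$ from \eqref{eq:update}, and choosing $g'$ so that the function associated to $(X',y',g')$ is $Z_1^{-1}\int G_{1-\zeta}(\cdot-\ell k)w(k)^Ndk$. Thus $T_N$ is the exact renormalisation map, up to a scalar factor. As long as $n$ remains near, the critical orbit is given by $z_0=(X_0,0,0)$ and $z_{n+1}=T_N(z_n,\lambda)$.

We need two lemmas. The first identifies the limit of $T_N$.

\begin{lem}[The limiting map]\label{lem:limitmap}
One can choose $\bar c_1$, $\bar c_2$ and a real $g_*\in\mathcal B$ such that the following holds. On each bounded subset of $\mathbb C^2\times\mathcal B\times\mathbb C$, the map $T_N$ is holomorphic for large $N$ and converges uniformly to
\[
T(X,y,g,\lambda)=\Big(\lambda+\mu X-\kappa y+\sS\frac{g-g_*}{W_*},\ \exp\Big[y-X-\sD\frac{g-g_*}{W_*}\Big],\ g_*\Big).
\]
Moreover, $I:=(\sS-\mu\sD)(g_*/W_*)$ is strictly positive.
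\end{lem}

By Cauchy's estimates, all derivatives converge too. The fixed points of $T$ with $y>0$ form a curve, given by
\[
X=y-\log y,\qquad g=g_*,\qquad\lambda=\lambda_\infty(y):=(\mu-1)\log y-(\gamma-1)y .
\]
Since $\gamma>1$, the function $\lambda_\infty$ has a non-degenerate maximum at $y_*=(\mu-1)/(\gamma-1)$. We take $\Lambda>|\lambda_\infty(y_*)|+1$. A direct calculation also shows that
\begin{equation}\label{eq:start}
T(X_0,0,0,\lambda)=T(\tilde X_0,-I/\gamma,g_*,\lambda)\qquad\text{for some }\tilde X_0=X_0+O(1).
\end{equation}
So the positivity of $I$ ensures that the orbit starts to the left of all these fixed points.

Let $n_*=\inf\{n:X_n>K(y_*+2)\}$. By Lemma \ref{lem:apriori} and \eqref{eq:X}, we have $n_*\ge1$, and $(s_n)$ is bounded if and only if $n_*=\infty$. If $n_*<\infty$ then $y_{n_*}>y_*+1$. The points $z_n$ with $n\le n_*$ lie in a bounded set that does not depend on $N$. By \eqref{eq:y}, the numbers $y_n$ with $1\le n\le n_*$ lie in a fixed compact interval $J\subset(0,\infty)$, which we enlarge to contain $y_*$ in its interior.

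By the implicit function theorem, for large $N$ there is a real analytic curve $(\hat z(y),\lambda_N(y))_{y\in J}$ of fixed points of $T_N$, parametrised by the second coordinate, which converges in $C^2$ to the curve above. In particular $\lambda_N$ is uniformly concave. It attains its maximum $\lambda_c=\lambda_\infty(y_*)+o(1)$ at a point $y_c=y_*+o(1)$. Thus $T_N$ has two fixed points on this curve when $\lambda$ is slightly less than $\lambda_c$, one when $\lambda=\lambda_c$, and none when $\lambda>\lambda_c$.

The second lemma says that the critical orbit behaves like the orbit of an increasing map of an interval. It has no additive error term, which is what allows us to locate the threshold exactly at fixed $N$.

\begin{lem}[Comparison]\label{lem:compare}
There are constants $c,C>0$ such that the following holds for large $N$. Let $n<n_*$ and $\hat y\in J$, and put $\tau=\lambda-\lambda_N(\hat y)$. Put $V_j=y_j-\hat y$ for $j\ge1$ and $V_0=-I/\gamma-\hat y$. If $V_n\ge0$ and $\tau\ge-cV_n$, then
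\[
c(V_n+|\tau|)\le V_{n+1}\le C(V_n+|\tau|).
\]
The same is true with $(V_n,V_{n+1},\tau)$ replaced by $(-V_n,-V_{n+1},-\tau)$. In both cases, $\|z_n-\hat z(\hat y)\|\le C(|V_n|+|\tau|)$ if $n\ge1$.
\end{lem}

We first deduce the proposition, and then return to the two lemmas.

\begin{proof}[Proof of Proposition \ref{prop:large}]
The parameter $\lambda$ is a smooth function of $\alpha$ with negative derivative. Define $\alpha_c$ by $\lambda=\lambda_c$. Its asymptotics follow from \eqref{eq:base}. By Lemmas \ref{lem:crit} and \ref{lem:apriori}, we need only consider $|\lambda|\le\Lambda$.

Suppose that $\lambda\le\lambda_c$. Lemma \ref{lem:compare} with $\hat y=y_c$ shows by induction that $y_n\le y_c$ for all $n\le n_*$. Hence $n_*=\infty$ and $\theta(\beta_c)=0$.

Suppose that $\lambda>\lambda_c$. For $1\le n<n_*$, Lemma \ref{lem:compare} with $\hat y=y_n$ gives
\begin{equation}\label{eq:drift}
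c\tau_n\le y_{n+1}-y_n\le C\tau_n,\qquad\|z_n-\hat z(y_n)\|\le C\tau_n,\qquad\text{where }\tau_n=\lambda-\lambda_N(y_n).
\end{equation}
Since $\tau_n\ge\lambda-\lambda_c>0$, we have $n_*<\infty$ and $\theta(\beta_c)>0$.

To prove \eqref{eq:miransky}, fix $N$ and let $\lambda\downarrow\lambda_c$. Implicit constants may now depend on $N$. By Lemma \ref{lem:apriori}(ii), the sequence $s_n$ reaches $S$ within $O(1)$ steps after time $n_*$. So \eqref{eq:growth} and Lemma \ref{lem:crit}(iii) give
\begin{equation}\label{eq:thetatime}
\log\theta(\beta_c)=-n_*\log\ell+O(1).
\end{equation}
Lemma \ref{lem:compare} with $n=0$ and $\hat y=y_c$ gives $y_1\le y_c-c$, while $y_{n_*}\ge y_c+1/2$. Thus $y_n$ increases through a neighbourhood of $y_c$. By \eqref{eq:drift}, it spends a bounded time outside any fixed such neighbourhood.

At the fixed point with $y=y_*$, the derivative $D_zT$ has spectrum $\{0,1,\gamma y_*\}$, and $1$ is a simple eigenvalue. Normalise its left eigenvector to take the value $1$ on the tangent of the fixed-point curve. Its value on $\partial_\lambda T$ is then $y_*/(y_*+\mu-2)>0$. Since $\lambda_N'(y_c)=0$, the vector $\hat z'(y_c)$ is an eigenvector of $D_zT_N$ at $(\hat z(y_c),\lambda_c)$ with eigenvalue exactly $1$. For large $N$ there is therefore a left eigenvector $l$ for this eigenvalue with $l(\hat z'(y_c))=1$ and $\vartheta:=l(\partial_\lambda T_N)>0$.

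Let $\xi_n=l(z_n-\hat z(y_c))$ and $B=-\lambda_N''(y_c)/2>0$. By \eqref{eq:drift} we have $\xi_n=y_n-y_c+O(\tau_n)$. As $(y_n,\lambda)\to(y_c,\lambda_c)$, it also gives
\begin{align*}
\xi_{n+1}-\xi_n&=l\Big(T_N(z_n,\lambda)-T_N\big(\hat z(y_n),\lambda_N(y_n)\big)-\big(z_n-\hat z(y_n)\big)\Big)\\
&=(\vartheta+o(1))\tau_n=(\vartheta+o(1))(\lambda-\lambda_c+B\xi_n^2).
\end{align*}
Each such step increases $\int^{\xi_n}d\xi/(\lambda-\lambda_c+B\xi^2)$ by $\vartheta+o(1)$. Hence
\[
n_*=\frac{\pi+o(1)}{\vartheta\sqrt{B(\lambda-\lambda_c)}},
\]
and \eqref{eq:miransky} follows from \eqref{eq:thetatime}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:limitmap}]
All estimates below are uniform on bounded sets of complex parameters. Let $\bar W=W_{\bar s,0}$. On the balls $B_j$ we have
\[
w^N=\bar W^N\big(e^u+o(1)\big)\quad\text{in }C^2,\qquad\text{where }u=Xu_1+yu_2+g/W_* .
\]
Outside the balls, $|w(k)|\le(1-c)e^{-c|k|^2}\|\bar W\|_\infty$. Since $\|G_{1-\zeta}(\cdot-\ell k)\|_{\mathcal B}\le Ce^{C|k|^2}$, the relative contribution of this region is exponentially small in $N$.

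The integrals over the balls are Laplace integrals with real phase $\log\bar W$ and an amplitude that is bounded in $C^2$. In particular $Z_0$ and $Z_1$ do not vanish, so $T_N$ is holomorphic. Laplace's method gives
\[
\frac{Z_0}{Z_1}=\exp\big[-N\Delta(\bar s,0)-\sD u+C'+o(1)\big],\qquad\frac{s'}\ell=r(\bar s,0)+\frac{\sS u/r_*+C''+o(1)}N,
\]
with real constants $C',C''$ depending only on $q$. By \eqref{eq:base2} and the identity $a_1\ell_*=r_*$, it follows that $y'$ converges to a constant multiple of $e^{-\sD u}$, and that $X'$ converges to $\lambda+\sS u$ plus a constant.

On $B_j$ with $j\ge1$, the complex measure $w^Ndk/Z_j$ has mean $s'v_j/\ell$ and covariance $(H_j^{-1}+o(1))/N$. Its third absolute central moment is $O(N^{-3/2})$. Expanding $G_{1-\zeta}(\cdot-\ell k)$ in $\mathcal B$ about the mean, we find that $g'$ converges to
\[
g_*=\frac{\ell_*^2}2\sum_{j=1}^q\operatorname{tr}\big[(H_j^{-1}-\mathrm{Id})\nabla^2G(\cdot-s_*v_j)\big].
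\]
The ball $B_0$ contributes only $O(1/N)$ to $g'$, because $p'=O(1/N)$. In view of \eqref{eq:coeff}, we can now choose $\bar c_1$ and then $\bar c_2$ so that the limit is $T$.

It remains to show that $I>0$. By Lemma \ref{lem:mf}(iii), we have $\frac12\ell_*^2(H_j^{-1}-\mathrm{Id})=A'\,\mathrm{Id}+A''v_jv_j^T$ with $A',A''>0$. Let $\omega_j=G(\cdot-s_*v_j)/W_*$, so that $\sum_j\omega_j(h)\,v_j\cdot h=a_1u_1(h)+s_*$. Then, modulo a linear combination of $1$ and $u_1$,
\[
\frac{g_*}{W_*}(rv_1)=r^2F(r),\qquad\text{where }F(r)=A'+A''\big(\rho^2+(1-\rho^2)\,\omega_1(rv_1)\big).
\]
The functional $\sS-\mu\sD$ annihilates $1$ and $u_1$, and $F$ is positive and increasing. Therefore
\[
I=\frac{r_*^2}{1-b}\big((1-b)F(r_*)+r_*F'(r_*)\big)>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:compare}]
Write $\hat z(\hat y)=(\hat X,\hat y,\hat g)$. Put $U_j=X_j-\hat X$ for $j\ge1$ and $U_0=\tilde X_0-\hat X$, and let $\Sigma_j=|U_j|+|V_j|+|\tau|$. We claim that, as long as the orbit stays in a fixed bounded set,
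\begin{equation}\label{eq:diff}
U_{j+1}=\tau+\mu U_j-\kappa V_j+o(\Sigma_j),\qquad V_{j+1}=t_j(V_j-U_j)+o(\Sigma_j),
\end{equation}
and $\|g_{j+1}-\hat g\|_{\mathcal B}=o(\Sigma_{j+1})$. Here $t_j$ is bounded above and below by positive constants, and the errors are uniform in $j$ as $N\to\infty$.

To see this, let $\eps_N\to0$ bound $T_N-T$ and its derivative on a large ball. The linear part of \eqref{eq:diff} has determinant $\gamma t_j$, so \eqref{eq:diff} implies $\Sigma_j\le C\Sigma_{j+1}$. For $j=0$ the claim holds with relative errors $O(\eps_N)$, by \eqref{eq:start} and because $\Sigma_0\ge I/\gamma$. Suppose that $j\ge1$ and $\|g_j-\hat g\|_{\mathcal B}\le\sqrt{\eps_N}\,\Sigma_j$. The mean value theorem gives \eqref{eq:diff}, and it also gives $\|g_{j+1}-\hat g\|_{\mathcal B}\le C\eps_N\Sigma_j\le\sqrt{\eps_N}\,\Sigma_{j+1}$. This proves the claim.

Choose $c_0\in(0,1/2)$ with $\mu-(\kappa+1)c_0>1$, and consider the cone
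\[
\mathcal C=\{(U,V,\tau):U>0,\ V\le c_0U,\ -c_0U\le\tau\le2U\}.
\]
We show that $(U_{n+1},V_{n+1},\tau)$ lies in neither $\mathcal C$ nor $-\mathcal C$. If $(U_j,V_j,\tau)\in\mathcal C$, then \eqref{eq:diff} gives $U_{j+1}\ge(1+c)U_j$ and $V_{j+1}\le0$, so the next point is in $\mathcal C$ too. Moreover $j+1$ is near and $y_{j+1}\le\hat y$, so Lemma \ref{lem:apriori}(iii) keeps $z_{j+1}$ in a fixed bounded set. We may therefore iterate indefinitely, and $U_j$ both stays bounded and grows geometrically. This is absurd. The argument for $-\mathcal C$ is the same, with boundedness coming from $X_{j+1}\le\hat X$ and Lemma \ref{lem:apriori}(i).

Now suppose that $V_n\ge0$ and $\tau\ge-cV_n$, and let $E=V_n+|\tau|$. For small $c$ we have $E\le\tau+\gamma V_n\le\gamma E$. The second equation in \eqref{eq:diff} gives $\Sigma_n\le C(E+|V_{n+1}|)$. Eliminating $U_n$,
\[
U_{n+1}=\tau+\gamma V_n-\mu V_{n+1}/t_n+o(E+|V_{n+1}|).
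\]
If $V_{n+1}<cE$ with $c$ small, then $U_{n+1}>E/2$ and $(U_{n+1},V_{n+1},\tau)\in\mathcal C$. If $V_{n+1}>CE$ with $C$ large, then $U_{n+1}<-E/c_0$ and the point lies in $-\mathcal C$. Both are impossible, so $cE\le V_{n+1}\le CE$. Then $\Sigma_n\le CE$, which gives the bound on $z_n-\hat z(\hat y)$. The form of \eqref{eq:diff} is unchanged when all signs are reversed, so the other case follows in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\zeta_0$ as in this section and take $N$ large, so that $L^{-\alpha_c}=O(1/N)$ is smaller than $\zeta_0$. Proposition \ref{prop:large} covers $L^{-\alpha}\le\zeta_0$, and Proposition \ref{prop:small} covers $L^{-\alpha}>\zeta_0$.
\end{proof}

\section{Scaling limits}\label{sec:limit}

For most $\alpha\ge\alpha_c$ we have shown only that the critical orbit is bounded. The following proposition, which holds for every $N\ge2$, turns compactness into convergence. Let $C_0$ be the space of continuous functions on $\R^{q-1}$ that vanish at infinity.

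\begin{prop}\label{prop:converge}
If $(w_n)$ is an orbit of $\RG$ that consists of non-negative functions and is precompact in $C_0$, then it converges uniformly.
\end{prop}

The operator $P$ is an Ornstein--Uhlenbeck operator. It is self-adjoint on $L^2(\Gamma)$, with eigenvalues $\ell^{-j}$, where $\Gamma$ is the centred Gaussian measure with covariance $\frac{1-\zeta}{\ell^2-1}\mathrm{Id}$. Let $\cH=P^{1/2}L^2(\Gamma)$, with the inner product for which $\langle Pf,u\rangle_\cH=\int fu\,d\Gamma$. This space embeds compactly in $L^2(\Gamma)$, and by Mehler's formula its unit ball is locally bounded in $C^1$. Let $\cX=\cH\cap C_0$. Then $P$ maps $C_0$ boundedly into $\cX$, and $\cX$ is dense in $\cH$. On $\cX$ define the polynomial
\[
\cF(w)=\frac1{N+1}\int w^{N+1}d\Gamma-\frac12\|w\|_\cH^2 .
\]
Its gradient with respect to $\langle\cdot,\cdot\rangle_\cH$ is $\nabla\cF(w)=\RG w-w$.

\begin{lem}\label{lem:loj}
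If $w\in\cX$ is a fixed point of $\RG$, there exist $a\in(0,1/2]$ and $C<\infty$ such that $|\cF(u)-\cF(w)|^{1-a}\le C\|\nabla\cF(u)\|_\cH$ for all $u$ in an $\cX$-neighbourhood of $w$.
\end{lem}

\begin{proof}
We follow Simon's reduction to finite dimensions \cite{Simon}. The operator $D\RG(u)=NP[u^{N-1}\,\cdot\,]$ is compact on $\cX$. It extends to a compact self-adjoint operator on $\cH$, which depends continuously on $u\in\cX$. Hence $D\RG(w)-\mathrm{Id}$ has index zero on both spaces. By density, its cokernel in $\cH$ has dimension at most that of its cokernel in $\cX$. Its kernel $\mathcal K$ is therefore the same in both spaces.

Let $\Pi$ be the $\cH$-orthogonal projection onto $\mathcal K$, and let $\Psi(u)=\nabla\cF(u)+\Pi(u-w)$. The derivative of $\Psi$ at $w$ is invertible on both spaces. So $\Psi$ has an analytic local inverse in $\cX$, and this inverse is also Lipschitz for the norm of $\cH$. For $u$ close to $w$, put $\xi=\Pi(u-w)$ and $\hat u=\Psi^{-1}(\xi)$. Then $\|u-\hat u\|_\cH\le C\|\nabla\cF(u)\|_\cH$. Let $f$ be the restriction of $\cF\circ\Psi^{-1}$ to $\mathcal K$. Since $\nabla\cF$ is $\cH$-Lipschitz on bounded subsets of $\cX$,
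\[
|\cF(u)-f(\xi)|\le C\|\nabla\cF(u)\|_\cH^2,\qquad|\nabla f(\xi)|\le C\|\nabla\cF(\hat u)\|_\cH\le C\|\nabla\cF(u)\|_\cH .
\]
The function $f$ is real analytic on a neighbourhood of $0$ in a finite-dimensional space. {\L}ojasiewicz's inequality \cite{Loj} states that such a function satisfies $|f(\xi)-f(0)|^{1-a}\le C|\nabla f(\xi)|$ near $0$, for some $a\in(0,1/2]$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:converge}]
The sequence $(w_n)_{n\ge1}$ is precompact in $\cX$, so the topologies of $\cX$ and $\cH$ agree on its closure. Let $d_n=\|w_{n+1}-w_n\|_\cH=\|\nabla\cF(w_n)\|_\cH$. By convexity of $t^{N+1}$ on $[0,\infty)$,
\[
\cF(w_{n+1})-\cF(w_n)\ge\langle w_{n+1},w_{n+1}-w_n\rangle_\cH-\tfrac12\|w_{n+1}\|_\cH^2+\tfrac12\|w_n\|_\cH^2=\tfrac12d_n^2 .
\]
Hence $d_n\to0$, and any limit point $w$ is a fixed point. Moreover $F_n=\cF(w)-\cF(w_n)$ decreases to $0$. Whenever $w_n$ is close to $w$, Lemma \ref{lem:loj} and concavity of $t^a$ give $d_n\le C(F_n^a-F_{n+1}^a)$. Choose $n$ with $F_n$ and $\|w_n-w\|_\cH$ both very small. By summing this inequality, we see that the orbit stays close to $w$ from then on and has finite length. It therefore converges to $w$.
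\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Since $(s_n)$ is bounded, all the $w_n$ are at most $1/2$ outside a fixed ball. By the recursion, $\eps=\limsup_{|h|\to\infty}\sup_nw_n(h)$ satisfies $\eps\le\eps^N$, so $\eps=0$. The $w_n$ are uniformly Lipschitz, so they are precompact in $C_0$. By Proposition \ref{prop:converge} they converge to a fixed point $w$, which is non-zero and hence positive. A multiple of $w$ is within $C\zeta$ of some $W_{s,p}$ with $(s,p)\in\cO'$. Comparing its values at $\pm r(s,p)v_1$ shows that $w$ is not radial.

For $R\ge0$ we have
\[
\int_{|h|\ge R}w_{n+1}\,dh=\ell^{q-1}\int w_n(k)^N\,\P\big(|\ell k+\sqrt{1-\zeta}\,Z|\ge R\big)\,dk .
\]
The $w_n$ vanish uniformly at infinity. Taking $R=0$ therefore gives $\|w_{n+1}\|_{L^1}\le C+\frac12\|w_n\|_{L^1}$, and taking $R$ large shows that their tails are uniformly small in $L^1$. So $w_n\to w$ in $L^1$. Now $w_n/\|w_n\|_{L^1}$ is the density of $Y_n+Z$ under $\P_n^{\rm per}$, so $Y_n=sL^{-(d+\alpha)n/2}\sum_{x\in\Lambda_n}\sigma_x$ converges in distribution. A symmetric Gaussian law is radial, so the limit is not Gaussian.

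Next, there is at most one tight sequence of probability measures satisfying $\pi_n=\pi_{n+1}Q_n$. Indeed, the total variation distance between two such sequences is non-decreasing in $n$. Suppose that it is eventually at least $\delta'>0$, and take a ball that carries all but $\delta'/2$ of each measure. The laws $Q_n(h,\cdot)$ with $h$ in this ball have a common component of mass at least $c>0$. The distance then increases by at least $c\delta'/2$ at every step, which is impossible. Since $0$ is the only phase, the laws $\pi_n$ of the vectors $h_n$ in Lemma \ref{lem:phase} form such a sequence for each extremal Gibbs measure. They determine that measure, so the Gibbs measure is unique.

The same uniqueness holds for the limiting kernel $Q(h,dk)=P(h,dk)w(k)^N/w(h)$, which is reversible with respect to the probability measure $\pi\propto w^{N+1}\Gamma$. Considering subsequential limits of $(\pi_{n+j})_{j\ge0}$, we deduce that $\pi_n\to\pi$. Let $\varphi_n(h)=\E_{n,h}Y_n=h+\nabla\log w_n(h)$. If $\|x\|=L^{n+1}$, then Lemma \ref{lem:rec} gives
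\[
s^2\ell^{2n}\,\E[\sigma_0\cdot\sigma_x]=\int|\varphi_n|^2d\pi_n\longrightarrow\int|h+\nabla\log w(h)|^2\,\pi(dh).
\]
Here we used that $\varphi_n$ converges locally uniformly and is bounded in $L^4(\pi_n)$, by \eqref{eq:phase}. The limit is finite, and it is positive because $w$ is not a multiple of $G$. Since $\ell^2=L^{d-\alpha}$, the theorem follows.
\end{proof}

\end{document}
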